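\documentclass[12pt,a4paper]{article}
\usepackage{amssymb,amsmath,mathrsfs,amsthm}
\usepackage[T1]{fontenc}
\usepackage[margin=2.7cm]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\newtheorem{assumption}{Assumption}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\E}{\mathscr{E}}
\newcommand{\m}{\mathfrak{m}}
\renewcommand{\d}{\mathrm{d}}
\newcommand{\dist}{\mathsf{d}}
\newcommand{\1}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Test}{\mathrm{Test}(M)}
\newcommand{\RCD}{\mathrm{RCD}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\dv}{div}

\title{\large\bf Parallel transport and constancy of the dimension\\ for tamed Dirichlet spaces and $\RCD(K,\infty)$ spaces}
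\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Bru\`e and Semola proved that an $\RCD(K,N)$ space with $N<\infty$ has constant dimension. Caputo, Gigli and Pasqualetto constructed parallel transport along Sobolev flows when the space is also non-collapsed. We prove both results with no upper bound on the dimension and no non-collapsing assumption, for every irreducible Dirichlet space tamed by a measure-valued lower Ricci bound. Bounded solutions of the transport equation come from Kato's inequality, as in the proof of the Hess--Schrader--Uhlenbrock inequality. They are shown to keep their length by testing against rapidly oscillating functions. As a consequence, every $\RCD(K,\infty)$ space is either rectifiable of a single finite dimension, or gives measure zero to every set of finite Hausdorff dimension.
\end{abstract}

\section{Statement of Main Theorems}

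\subsection{Framework}

Let $M$ be a Lusin space and $\m$ a $\sigma$-finite Borel measure of full support. We fix a quasi-regular, strongly local, symmetric Dirichlet form $(\E,D(\E))$ on $L^2(M;\m)$ with carr\'e du champ $\Gamma$, so that $\E(f,g)=\int_M\Gamma(f,g)\,\d\m$. Its generator is $\Delta$ and its semigroup is $(P_t)_{t\ge0}$. A Borel set $E$ is \emph{invariant} if multiplication by $\1_E$ commutes with every $P_t$. The space is \emph{irreducible} if every invariant set is null or conull.

\begin{assumption}\label{asmp}
The space is \emph{tamed} in the sense used in \cite{Ku}: the Bakry--\'Emery condition ${\sf BE}_2(\kappa,\infty)$ of \cite{ERST} holds for a signed smooth measure $\kappa$, with $\kappa^+$ of Dynkin class and $2\kappa^-$ of extended Kato class.
\end{assumption}

This assumption is in force throughout. The consequences that we need are listed in Lemmas~\ref{lem:test} and~\ref{lem:calc}. Every $\RCD(K,\infty)$ space satisfies it with $\kappa=K\m$; see \cite{AGS,AGMR,Sa}.

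We use the vector calculus of Braun \cite{Br}, which extends that of Gigli \cite{Gi}. Thus $L^2(TM)$ is the tangent module, $\dv$ is the $L^2$-divergence, and
\[
\Test:=\{f\in D(\Delta)\cap L^\infty(M;\m)\mid \Gamma(f)\in L^\infty(M;\m),\ \Delta f\in D(\E)\}.
\]
The space $H^{1,2}(TM)$ is the closure of the span of the fields $g\nabla f$, with $f\in\Test$ and $g\in\Test\cup\R\1_M$, in the norm $(\|X\|_2^2+\|\nabla X\|_2^2)^{1/2}$. Here $\nabla X$ is the covariant derivative, and $\|\cdot\|_p$ always denotes the $L^p$-norm of the pointwise norm. For a vector field $Z$, we define $\nabla_Zf:=\la Z,\nabla f\ra$ on functions and $\la\nabla_ZX,Y\ra:=\la\nabla X\,|\,Z\otimes Y\ra$ on vector fields. A function, vector field or path is called \emph{bounded} if its pointwise norm is essentially bounded.

\begin{defn}[Dimension]
For $k\in\N$, let $E_k$ be the essential union of the Borel sets $A$ of finite measure for which there are $X_1,\dots,X_k\in L^2(TM)$ with $\la X_i,X_j\ra=\delta_{ij}\1_A$. With $E_0:=M$, put
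\[
\dim(x):=\sup\{k\mid x\in E_k\}\in\N\cup\{0,\infty\}.
\]
\end{defn}

This is the local dimension of $L^2(TM)$. We next describe the flows along which vectors will be transported. Fix $I:=[0,T]$.

\begin{defn}[Admissible drift]
A measurable map $b:I\to L^2(TM)$ is \emph{admissible} if there are $L\geq0$ and $a\in L^2(I)$ such that the following hold for a.e.\ $s$.
\begin{enumerate}
\item $b_s\in D(\dv)$ and $|b_s|+|\dv b_s|\le L$.
\item There is $\beta_s\in L^2(M;\m)$ such that, for every $f\in\Test$,
\begin{equation}\label{eq:adm}
\nabla_{b_s}f\in D(\E)\quad\text{and}\quad |\nabla(\nabla_{b_s}f)-\nabla_{b_s}\nabla f|\le\beta_s|\nabla f|.
\end{equation}
\item $\|\beta_s\|_2+\|\dv b_s\|_2\le a(s)$.
\end{enumerate}
\end{defn}

Condition \eqref{eq:adm} holds with $\beta_s=|\nabla b_s|$ for bounded Sobolev vector fields; see Lemma~\ref{lem:adm} and Example~\ref{ex:rcd}.

Functions and vector fields will be treated together. The pair $(H,V)$ stands for $(L^2(M;\m),D(\E))$ in the \emph{scalar case} and for $(L^2(TM),H^{1,2}(TM))$ in the \emph{vector case}.

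\begin{defn}[Solutions]
A \emph{regular path} is an element $Y$ of $H^1(I;H)\cap L^2(I;V)$. Its derivative along $b$ is
\[
DY:=\partial_sY+\nabla_bY\in L^2(I;H).
\]
Let $w\in L^2(I;H)$. A weakly continuous map $v:I\to H$ is a \emph{weak solution} of $Dv=w$ if, for all $Z\in V$ and $r,s\in I$,
\begin{equation}\label{eq:weak}
\int_M\la v_s-v_r,Z\ra\,\d\m=\int_r^s\!\!\int_M\big(\la w,Z\ra+\la v,\nabla_bZ+(\dv b)Z\ra\big)\,\d\m\,\d s'.
\end{equation}
It is a \emph{strong solution} if there are regular paths $Y^j$ with $Y^j\to v$ in $C(I;H)$ and $DY^j\to w$ in $L^2(I;H)$.
\end{defn}

\subsection{Main Results}

\begin{thm}[Parallel transport]\label{thm:PT}
Let $b$ be admissible.
\begin{enumerate}
\item In both the scalar and the vector case, for all $r\in I$, $Z\in H$ and $w\in L^2(I;H)$, the equation $Dv=w$ has exactly one weak solution with $v_r=Z$. This solution is strong.
\item For $w=0$, write $v_s=U_{s,r}Z$ in the scalar case and $v_s=\Pi_{s,r}Z$ in the vector case. Then $U=U_{s,r}$ and $\Pi=\Pi_{s,r}$ are continuous linear bijections of $H$, with inverses $U_{r,s}$ and $\Pi_{r,s}$, and they map bounded elements to bounded elements. For bounded $f,g\in L^2(M;\m)$ and bounded $X,Y\in L^2(TM)$,
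\begin{equation}\label{eq:iso}
U(fg)=Uf\,Ug,\qquad \Pi(fX)=Uf\,\Pi X,\qquad \la\Pi X,\Pi Y\ra=U\la X,Y\ra.
\end{equation}
\end{enumerate}
\end{thm}

On an $\RCD(K,\infty)$ space, $U_{s,0}$ is composition with the inverse of the flow of $b$. In that case \eqref{eq:iso} says that $\Pi_{s,0}$ is a fibrewise isometry covering the flow.

\begin{thm}[Constancy of the dimension]\label{thm:dim}
Every set $E_k$ is invariant. If the space is irreducible, then $\dim$ is $\m$-a.e.\ equal to a constant $n\in\N\cup\{0,\infty\}$.
\end{thm}

Constancy of the dimension was proved for Ricci limit spaces by Colding and Naber \cite{CN}, and for $\RCD(K,N)$ spaces with $N<\infty$ by Bru\`e and Semola \cite{BS}. Deng \cite{De} gave a second proof of the latter result. These arguments need $N<\infty$, since they use volume doubling together with Green function estimates or Laplacian comparison. For recent work on the parameter $N$ of unweighted spaces, see \cite{BG}.

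Parallel transport on Alexandrov spaces goes back to Petrunin \cite{Pe}. Gigli and Pasqualetto \cite{GP} introduced it on $\RCD(K,\infty)$ spaces. They proved uniqueness, obtained existence under an additional hypothesis on the space, and observed that existence forces the dimension to be constant. Caputo, Gigli and Pasqualetto \cite{CGP} then proved existence and uniqueness along Sobolev flows on non-collapsed $\RCD(K,N)$ spaces, using the flow estimates of \cite{BDS}.

To our knowledge, constancy of the dimension has remained open for $\RCD(K,\infty)$ spaces, and parallel transport has remained open even for collapsed $\RCD(K,N)$ spaces. Theorems~\ref{thm:PT} and~\ref{thm:dim} settle both questions. As in \cite{CGP}, the transport is along a flow. We make no claim about a single curve or an arbitrary test plan.

Our starting point is Kuwae's proof \cite{Ku} of the Hess--Schrader--Uhlenbrock inequality $|P_t^{\rm HK}\omega|\le P_t^\kappa|\omega|$ for the heat flow of $1$-forms on a tamed space. There, following \cite{HSU,Ou}, Kato's inequality turns an $L^2$-evolution of sections into a pointwise bound. We apply this mechanism to the Bochner Laplacian with a drift and let the viscosity vanish. This gives bounded weak solutions of $Dv=0$.

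The main difficulty is that length might be lost in the limit, at places where the available test fields degenerate. We therefore build test fields with nearly arbitrary initial value, whose derivative along $b$ is controlled independently of that value. They are obtained by transporting the oscillating function $e^{if/\eps}$ and smoothing it at scale $\eps$. The required estimate is a version, for gradients, of the commutator lemma of DiPerna--Lions \cite{DL} and Ambrosio--Trevisan \cite{AT}.

\medskip

Theorem~\ref{thm:dim} leads to the following structure theorem.

\begin{cor}[Structure of $\RCD(K,\infty)$ spaces]\label{cor:RCD}
Let $(M,\dist,\m)$ be an $\RCD(K,\infty)$ space. Then $L^2(TM)$ has constant dimension $n\in\N\cup\{0,\infty\}$.
\begin{enumerate}
\item If $n<\infty$, then $\m$-almost all of $M$ is covered by countably many compact sets, each bi-Lipschitz equivalent to a subset of $\R^n$. Moreover $\m\ll\mathscr H^n$.
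\item If $n=\infty$, then $\m$ vanishes on every Borel set of finite Hausdorff dimension.
\end{enumerate}
\end{cor}

For $\RCD(K,N)$ spaces with $N<\infty$, rectifiability is due to Mondino and Naber \cite{MN}, and absolute continuity to \cite{DMR,GP2,KM}. The paper \cite{MN} also describes the tangent cones, which we do not consider.

\section{Test functions and covariant derivative}

We quote two lemmas. Both are also recalled in \cite{Ku}, and we number the results of \cite{Br} as they are cited there.

\begin{lem}[{\cite[Proposition~6.8]{ERST}, \cite[Lemma~3.2]{Sa}, \cite[Section~3]{Ku}}]\label{lem:test}
The space $\Test$ is dense in $D(\E)$. If $f_1,\dots,f_k\in\Test$ and $\Phi$ is smooth with $\Phi(0)=0$, then $\Phi(f_1,\dots,f_k)\in\Test$ and $\Gamma(f_i,f_j)\in D(\E)$. For bounded $f\in L^2(M;\m)$ and $t>0$, we have $P_tf\in\Test$ and
\[
\|\nabla P_tf\|_\infty\le C(t\wedge1)^{-1/2}\|f\|_\infty .
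\]
\end{lem}

\begin{lem}[{\cite[Sections~2, 5, 6 and Lemma~8.8]{Br}}]\label{lem:calc}
\leavevmode
\begin{enumerate}
\item $L^2(TM)$ is a separable Hilbert module generated by gradients. The space $H^{1,2}(TM)$ is a separable Hilbert space, dense in $L^2(TM)$.
\item The gradient maps $D(\Delta)$ continuously into $H^{1,2}(TM)$, and $\nabla\nabla f$ is symmetric.
\item Let $f\in D(\E)$ and $X,Y\in H^{1,2}(TM)$ be bounded. Then $fX\in H^{1,2}(TM)$ and $\la X,Y\ra\in D(\E)$, and for every vector field $Z$,
\[
\nabla(fX)=\nabla f\otimes X+f\nabla X,\qquad \nabla_Z\la X,Y\ra=\la\nabla_ZX,Y\ra+\la X,\nabla_ZY\ra .
\]
\end{enumerate}
\end{lem}

Note that bounded elements are dense in $V$ in both cases. For $\eps\in\,]0,1]$ put
\[
J_\eps:=(1-\eps^2\Delta)^{-1}=\int_0^\infty e^{-t}P_{\eps^2t}\,\d t,\qquad
(f,g)_{(\eps)}:=\int_Mfg\,\d\m+\eps^2\E(f,g),
\]
and let $\|\cdot\|_{(\eps)}$ be the associated norm. Then $(J_\eps g,\phi)_{(\eps)}=\int_Mg\phi\,\d\m$, so $\|J_\eps g\|_{(\eps)}\le\|g\|_2$. For bounded $g\in L^2(M;\m)$, Lemma~\ref{lem:test} and the identity $\eps^2\Delta J_\eps g=J_\eps g-g$ give
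\begin{equation}\label{eq:res}
\|J_\eps g\|_\infty+\eps\|\nabla J_\eps g\|_\infty+\eps^2\|\Delta J_\eps g\|_\infty\le C\|g\|_\infty .
\end{equation}

\begin{lem}\label{lem:adm}
Let $b\in L^2(TM)$ be bounded.
\begin{enumerate}
\item If $b\in H^{1,2}(TM)$, then \eqref{eq:adm} holds with $\beta=|\nabla b|$.
\item If \eqref{eq:adm} holds for all test functions, then it holds for $f=J_\eps g$ whenever $g\in L^2(M;\m)$ is bounded.
\end{enumerate}
\end{lem}

\begin{proof}
By Lemma~\ref{lem:calc}, $\nabla_Z\la b,\nabla f\ra=\la\nabla_Zb,\nabla f\ra+\la\nabla_b\nabla f,Z\ra$. This proves (1).

For (2), the test functions $f_t:=P_tf=J_\eps P_tg$ converge to $f$ in $D(\Delta)$ as $t\to0$. Hence $\nabla_b\nabla f_t\to\nabla_b\nabla f$ in $L^2$. Their gradients are uniformly bounded by \eqref{eq:res}, so $\beta|\nabla f_t-\nabla f|\to0$ in $L^2$. Applied to $f_t-f_{t'}$, \eqref{eq:adm} now shows that $\nabla_bf_t$ is Cauchy in $D(\E)$. We pass to the limit.
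\end{proof}

\section{Transport equations}

In this section and the next, $b$ is admissible and $C$ denotes constants depending only on the space, $T$ and $L$. For $X,Y\in V$ and a.e.\ time,
\begin{equation}\label{eq:ibp}
\int_M\big(\la\nabla_bX,Y\ra+\la X,\nabla_bY\ra+(\dv b)\la X,Y\ra\big)\,\d\m=0 .
\end{equation}
For bounded $X,Y$ this follows from the Leibniz rule and the definition of $\dv$. The general case follows by density. In particular, a regular path $Y$ is a weak solution with source $DY$.

A weak solution $v$ of $Dv=w$ belongs to $L^\infty(I;H)\cap H^1(I;V^*)$. For every regular path $Y$ it satisfies
\begin{equation}\label{eq:weak2}
\int_M\big(\la v_s,Y_s\ra-\la v_r,Y_r\ra\big)\d\m=\int_r^s\!\!\int_M\big(\la w+(\dv b)v,Y\ra+\la v,DY\ra\big)\,\d\m\,\d s'.
\end{equation}
Indeed, this is clear for $Y\in C^1(I;V)$, and we may mollify $Y$ in time. Taking $v=Y$ and using Gronwall's lemma, we obtain
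\begin{equation}\label{eq:energy}
\|Y_s\|_2\le C\Big(\|Y_r\|_2+\Big|\int_r^s\|DY\|_2\,\d s'\Big|\Big),\qquad r,s\in I.
\end{equation}
By approximation, \eqref{eq:weak2} and \eqref{eq:energy} remain true when $Y$ is a strong solution.

\begin{lem}\label{lem:crit}
Let $v$ be a weak solution of $Dv=w$. Suppose that $Y^j$ are bounded regular paths, that $Y^j_s\to v_s$ in $H$ for every $s$, and that $\sup_j\|DY^j\|_{L^2(I;H)}<\infty$. Then $v$ is strong, and the approximating paths can be chosen bounded.
\end{lem}

\begin{proof}
By \eqref{eq:energy}, $\sup_{j,s}\|Y_s^j\|_2<\infty$. Passing to the limit in \eqref{eq:weak} for $Y^j$, we find that $DY^j\rightharpoonup w$ in $L^2(I;H)$. By Mazur's lemma, suitable convex combinations of the tails of $(Y^j)$ have derivatives converging strongly to $w$. By \eqref{eq:energy}, these combinations converge in $C(I;H)$.
\end{proof}

In the next lemma, a dot denotes the product of two functions, the product of a function and a vector field, or the scalar product of two vector fields.

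\begin{lem}\label{lem:prod}
Let $v$ be a bounded weak solution of $Dv=w$, and let $Y$ be a bounded regular path. Then $v\cdot Y$ is a weak solution with source $w\cdot Y+v\cdot DY$.
\end{lem}

\begin{proof}
The path $v\cdot Y$ is weakly continuous. Let $Z$ be a bounded element of the space $V$ that corresponds to $v\cdot Y$. Then $\la v\cdot Y,Z\ra=\la v,Y\cdot Z\ra$. By Lemma~\ref{lem:calc}(3), $Y\cdot Z$ is regular and $D(Y\cdot Z)=DY\cdot Z+Y\cdot\nabla_bZ$. Inserting $Y\cdot Z$ into \eqref{eq:weak2} gives \eqref{eq:weak} for $v\cdot Y$. The restriction to bounded $Z$ is removed by density.
\end{proof}

The next proof is the domination argument of \cite{Ku,Ou}, with a drift added and a constant as the dominating solution.

\begin{lem}[Domination]\label{lem:dom}
For every bounded $Z\in H$ and $r\in I$, there is a weak solution of $Dv=0$ with $v_r=Z$ and $|v_s|\le\|Z\|_\infty$ for all $s$.
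\end{lem}

\begin{proof}
Reversing time replaces $b$ by $-b$, so it suffices to work on $[r,T]$. For $\sigma\in\,]0,1]$ consider the forms
\[
\mathfrak a_s(X,Y):=\sigma\int_M\la\nabla X\,|\,\nabla Y\ra\,\d\m+\int_M\la\nabla_{b_s}X,Y\ra\,\d\m,\qquad X,Y\in V.
\]
They are uniformly continuous on $V\times V$, and $\mathfrak a_s(X,X)\ge\sigma\|\nabla X\|_2^2-\frac L2\|X\|_2^2$ by \eqref{eq:ibp}. Lions' theorem \cite[Chapter~3]{LM} gives $v^\sigma\in L^2([r,T];V)\cap H^1([r,T];V^*)$ with $\partial_sv^\sigma+\mathfrak a_s(v^\sigma,\cdot)=0$ and $v_r^\sigma=Z$. It satisfies
\begin{equation}\label{eq:visc}
\sup_s\|v^\sigma_s\|_2^2+\sigma\int_r^T\|\nabla v^\sigma_s\|_2^2\,\d s\le C\|Z\|_2^2 .
\end{equation}

Let $\gamma:[0,\infty[\,\to[0,1]$ be smooth and nondecreasing, zero exactly on $[0,\|Z\|_\infty^2]$, and constant near infinity. Put $\hat\gamma(u):=\int_0^u\gamma$ and
\[
\Phi(X):=\frac12\int_M\hat\gamma(|X|^2)\,\d\m,\qquad N(X):=\gamma(|X|^2)X .
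\]
Then $N$ is Lipschitz on $H$ and is the gradient of $\Phi$. Let $X\in V$ be bounded. By Lemma~\ref{lem:calc}(3), $N(X)\in V$ with $\|N(X)\|_V\le C_\gamma\|X\|_V$, and we have Kato's inequality in the form
\[
\la\nabla X\,|\,\nabla N(X)\ra=\gamma(|X|^2)|\nabla X|^2+\tfrac12\gamma'(|X|^2)\big|\nabla|X|^2\big|^2\ge0 .
\]
Moreover $\la\nabla_bX,N(X)\ra=\frac12\nabla_b\hat\gamma(|X|^2)$. Therefore
\begin{equation}\label{eq:kato}
\mathfrak a_s(X,N(X))\ge-L\,\Phi(X).
\end{equation}
If bounded $X_j$ converge to $X$ in $V$, then $N(X_j)\rightharpoonup N(X)$ in $V$. So \eqref{eq:kato} and the bound on $\|N(X)\|_V$ hold for all $X\in V$.

Mollification in time now justifies the chain rule
\[
\frac{\d}{\d s}\Phi(v_s^\sigma)=-\mathfrak a_s(v_s^\sigma,N(v_s^\sigma))\le L\,\Phi(v^\sigma_s).
\]
Since $\Phi(Z)=0$, we conclude that $|v^\sigma_s|\le\|Z\|_\infty$.

For $X\in V$, the functions $s\mapsto\int_M\la v_s^\sigma,X\ra\,\d\m$ are equicontinuous by \eqref{eq:ibp} and \eqref{eq:visc}. Along a sequence $\sigma\to0$, therefore, $v_s^\sigma$ converges weakly for every $s$, and the limit is weakly continuous. The viscous term disappears by \eqref{eq:visc}, so the limit is the required solution.
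\end{proof}

The $L^2$ part of the following estimate is a resolvent form of the commutator lemma in \cite{AT}. We shall also need the gradient part.

\begin{lem}[Commutator estimate]\label{lem:comm}
Let $g$ be a bounded scalar weak solution of $Dg=w$, and put $h:=J_\eps g$. Then $h$ and $\nabla h$ are bounded regular paths, and for a.e.\ $s$,
\begin{equation}\label{eq:comm}
\|(Dh-J_\eps w)_s\|_{(\eps)}\le C\|g\|_\infty\,a(s).
\end{equation}
If $w=0$, then
\begin{equation}\label{eq:comm2}
\|(Dh)_s\|_2+\eps\|(D\nabla h)_s\|_2\le C\|g\|_\infty\,a(s).
\end{equation}
\end{lem}

\begin{proof}
The operator $J_\eps$ maps $D(\E)^*$ continuously to $D(\E)$, so
\[
h\in H^1(I;D(\E))\cap L^\infty(I;D(\Delta)).
\]
Together with \eqref{eq:res} and Lemma~\ref{lem:calc}(2), this gives the first assertion.

We work at a fixed generic time. Write $\Lambda f:=\nabla(\nabla_bf)-\nabla_b\nabla f$. By Lemma~\ref{lem:adm}, the function $\rho:=Dh-J_\eps w$ lies in $D(\E)$, and $|\Lambda h|\le\beta|\nabla h|$. Let $\phi\in\Test$. Since $g=h-\eps^2\Delta h$, the equation for $g$ reads
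\[
(\partial_sh-J_\eps w,\phi)_{(\eps)}=\int_M(h-\eps^2\Delta h)(\nabla_b\phi+\phi\dv b)\,\d\m .
\]
Add $(\nabla_bh,\phi)_{(\eps)}$ to both sides. The terms without $\eps^2$ cancel by \eqref{eq:ibp}, and we get
\begin{align*}
(\rho,\phi)_{(\eps)}&=\eps^2\int_M\big(\la\nabla h,\nabla(\nabla_b\phi)\ra+\la\nabla(\nabla_bh),\nabla\phi\ra-\phi\,\Delta h\dv b\big)\,\d\m\\
&=\eps^2\int_M\big(\la\nabla h,\Lambda\phi\ra+\la\Lambda h,\nabla\phi\ra-(\la\nabla h,\nabla\phi\ra+\phi\,\Delta h)\dv b\big)\,\d\m .
\end{align*}
The second equality is \eqref{eq:ibp} for $\nabla h$ and $\nabla\phi$. By \eqref{eq:res},
\[
|(\rho,\phi)_{(\eps)}|\le 2a\,\eps^2\big(\|\nabla h\|_\infty\|\nabla\phi\|_2+\|\Delta h\|_\infty\|\phi\|_2\big)\le C\|g\|_\infty\,a\,\|\phi\|_{(\eps)} .
\]
Test functions are dense in $D(\E)$, so \eqref{eq:comm} follows. If $w=0$, then $Dh=\rho$ and $D\nabla h=\nabla\rho-\Lambda h$, which gives \eqref{eq:comm2}.
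\end{proof}

\begin{cor}\label{cor:scalar}
Every bounded scalar weak solution is strong, with bounded approximating paths. In particular it satisfies \eqref{eq:energy}.
\end{cor}

\begin{proof}
Apply Lemma~\ref{lem:crit} to $J_\eps g$ as $\eps\to0$, using \eqref{eq:comm}.
\end{proof}

\section{Proof of Theorem~\ref{thm:PT}}

We have to extend Corollary~\ref{cor:scalar} to vector fields. The first step is to compute the action of $J_\eps$ on oscillating functions. All operators are extended complex linearly.

\begin{lem}\label{lem:wave}
Let $f\in\Test$ and $\chi\in L^2(M;\m)$. Put $e_\eps:=e^{if/\eps}$ and $\psi:=\chi/(1+|\nabla f|^2)$. Then
\[
\|J_\eps(\chi e_\eps)-\psi e_\eps\|_2+\|\eps\nabla J_\eps(\chi e_\eps)-i\psi e_\eps\nabla f\|_2\longrightarrow0\qquad\text{as }\eps\to0 .
\]
\end{lem}

\begin{proof}
The expressions inside the norms are linear in $\psi$, and have norm at most $C_f\|\psi\|_2$ uniformly in $\eps$. So we may assume $\psi\in\Test$. The real and imaginary parts of $\psi e_\eps$ are then test functions, and the chain rule gives
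\[
(1-\eps^2\Delta)(\psi e_\eps)=\chi e_\eps-\eps\,e_\eps\big(i\psi\Delta f+2i\Gamma(\psi,f)+\eps\Delta\psi\big).
\]
Hence $\|J_\eps(\chi e_\eps)-\psi e_\eps\|_{(\eps)}=O(\eps)$. Finally, $\eps\nabla(\psi e_\eps)=i\psi e_\eps\nabla f+\eps e_\eps\nabla\psi$.
\end{proof}

The next lemma is the central step. Its constants do not depend on $Z$ or on $\delta$.

\begin{lem}\label{lem:fields}
Let $Z\in L^2(TM)$ with $|Z|\le1$, let $r\in I$ and let $\delta>0$. There is a regular path $Y$ of vector fields such that
\[
\|Y_r-Z\|_2\le\delta,\qquad |Y|\le C,\qquad \|(DY)_s\|_2\le C\,a(s)\quad\text{for a.e. }s .
\]
\end{lem}

\begin{proof}
The map $\Psi(X):=4X/(1+|X|^2)^2$ is Lipschitz on $L^2(TM)$. On $[0,\frac12]$, the function $u\mapsto4u/(1+u^2)^2$ is increasing, is at least $u$, and takes every value in $[0,1]$. Thus $Z=\Psi(X')$ for some $X'$ with $|X'|\le|Z|$. By Lemmas~\ref{lem:test} and~\ref{lem:calc}(1), there is a finite sum
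\[
X=\sum_j\1_{A_j}\nabla f_j\quad\text{with}\quad\|\Psi(X)-Z\|_2\le\delta/2,
\]
where $f_j\in\Test$ and the $A_j$ are disjoint sets of finite measure.

Apply Lemma~\ref{lem:dom} to real and imaginary parts. It gives a complex weak solution of $Dg=0$ with $|g|\le2$ and
\[
g_r=\sum_j\1_{A_j}e^{if_j/\eps}.
\]
Put $h:=J_\eps g$ and
\[
Y:=4\,\mathrm{Im}\big(\bar h\,\eps\nabla h\big).
\]
By \eqref{eq:res}, both $h$ and $\eps\nabla h$ are bounded by $C$. By Lemma~\ref{lem:calc}(3) and \eqref{eq:comm2}, the path $Y$ is regular, with $|Y|\le C$ and $\|(DY)_s\|_2\le Ca(s)$. These bounds hold for every $\eps$.

By Lemma~\ref{lem:wave} and linearity, as $\eps\to0$,
\[
\Big\|h_r-\frac{g_r}{1+|X|^2}\Big\|_2+\Big\|\eps\nabla h_r-\frac{i\,g_rX}{1+|X|^2}\Big\|_2\longrightarrow0 .
\]
All four terms are uniformly bounded, and $|g_r|^2X=X$. Hence $Y_r\to\Psi(X)$ in $L^2(TM)$, and it suffices to take $\eps$ small.
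\end{proof}

\begin{lem}\label{lem:apriori}
Let $v$ be a bounded weak solution of $Dv=w$ in the vector case. For all $r,s\in I$,
\[
\|v_s\|_2\le C\Big(\|v_r\|_2+\Big|\int_r^s\big(\|w\|_2+\|v\|_\infty\,a\big)\,\d s'\Big|\Big).
\]
\end{lem}

\begin{proof}
For $\eta>0$, apply Lemma~\ref{lem:fields} at time $s$ to $Z:=v_s/(|v_s|\vee\eta)$. By Lemma~\ref{lem:prod}, $\la v,Y\ra$ is a bounded scalar weak solution with source $\la w,Y\ra+\la v,DY\ra$. By Corollary~\ref{cor:scalar}, $\|\la v_s,Y_s\ra\|_2$ is at most the right-hand side of the assertion. Letting $\delta\to0$ gives the same bound for $\|\la v_s,Z\ra\|_2$. As $\eta\to0$, $\la v_s,Z\ra$ increases to $|v_s|$.
\end{proof}

\begin{lem}\label{lem:strong}
Every bounded weak solution of $Dv=0$ in the vector case is strong, with bounded approximating paths.
\end{lem}

\begin{proof}
We may assume $|v|\le1$, and we extend $a$ by zero outside $I$. Let $\ell\in\N$, $\tau:=T/\ell$ and $s_k:=k\tau$ for $0\le k\le\ell$. Let $\theta_k$ be the piecewise affine functions on $I$ with $\theta_k(s_j)=\delta_{jk}$. By Lemma~\ref{lem:fields}, choose paths $Y^k$ with $\|Y^k_{s_k}-v_{s_k}\|_2\le\tau$. Lemma~\ref{lem:apriori}, applied to $v-Y^k$, gives
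\[
\|v_s-Y_s^k\|_2\le C\Big(\tau+\int_{s-\tau}^{s+\tau}a\,\d s'\Big)\qquad\text{if }|s-s_k|\le\tau .
\]
So the bounded regular paths $Y:=\sum_k\theta_kY^k$ converge to $v$ in $H$, uniformly in time, as $\ell\to\infty$. Since $\sum_k\theta_k'=0$,
\[
DY=\sum_k\theta_k\,DY^k+\sum_k\theta_k'\,(Y^k-v),
\]
and hence
\[
\|(DY)_s\|_2\le C\Big(1+a(s)+\frac1\tau\int_{s-\tau}^{s+\tau}a\,\d s'\Big).
\]
The $L^2(I)$-norm of the right-hand side is bounded independently of $\tau$. Lemma~\ref{lem:crit} applies.
\end{proof}

\begin{proof}[\bf Proof of Theorem~\ref{thm:PT}]
By Lemma~\ref{lem:dom}, Corollary~\ref{cor:scalar} and Lemma~\ref{lem:strong}, every bounded $Z\in H$ is the value, at any prescribed time, of a bounded strong solution $z$ of $Dz=0$. By \eqref{eq:energy}, $\sup_s\|z_s\|_2\le C\|Z\|_2$.

\emph{Uniqueness.} Let $v$ be a weak solution of $Dv=0$ with $v_r=0$. Fix $s$, and take $z$ as above with $z_s=Z$. By \eqref{eq:weak2},
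\[
\int_M\la v_s,Z\ra\,\d\m=\int_r^s\!\!\int_M(\dv b)\la v,z\ra\,\d\m\,\d s' .
\]
Therefore $\|v_s\|_2\le C|\int_r^s\|v\|_2\,\d s'|$, and $v=0$ by Gronwall's lemma.

\emph{Existence.} By \eqref{eq:energy}, the pairs $(v_r,Dv)$ coming from strong solutions form a closed subspace $\mathscr S$ of $H\times L^2(I;H)$. It contains $(Z,0)$ for bounded $Z$, hence for all $Z$. So the solution operators $S_{s,r}$ of the homogeneous equation are defined and continuous on $H$. Uniqueness gives $S_{r,s}S_{s,r}=\mathrm{Id}$.

Let $\theta\in C^1(I)$ with $\theta(r)=0$. The path $\theta(s)S_{s,r}Z$ shows that $(0,\theta'S_{\cdot,r}Z)\in\mathscr S$. If $u\in L^2(I;H)$ is orthogonal to all these sources, then by separability $u_s\perp S_{s,r}H=H$ for a.e.\ $s$. Hence $\mathscr S$ is the whole space, which proves (1).

\emph{The identities \eqref{eq:iso}.} Let $v,v'$ be bounded solutions with zero source. Choose bounded regular paths $Y^j\to v'$ with $DY^j\to0$. By Lemma~\ref{lem:prod}, $v\cdot Y^j$ is a weak solution with source $v\cdot DY^j$. In the limit, $D(v\cdot v')=0$. Now \eqref{eq:iso} follows from uniqueness.
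\end{proof}

\section{Proof of Theorem~\ref{thm:dim}}

\begin{proof}[\bf Proof of Theorem~\ref{thm:dim}]
Put $E:=E_k$. Let $f=J_1g$ with $g\in L^2(M;\m)$ bounded. By \eqref{eq:res} and Lemmas~\ref{lem:calc} and~\ref{lem:adm}, the time-independent drift $b:=\nabla f$ is admissible on $I=[0,1]$, and $\dv b=\Delta f$.

Fix $s$ and write $U:=U_{s,0}$, $\Pi:=\Pi_{s,0}$. Since $U$ is multiplicative, it maps indicators of sets of finite measure to indicators and preserves inclusions. Let $A\subset E$ have finite measure. By countable gluing there are $X_1,\dots,X_k$ with $\la X_i,X_j\ra=\delta_{ij}\1_A$. Then $\la\Pi X_i,\Pi X_j\ra=\delta_{ij}U\1_A$, so $U\1_A\le\1_E$. In the same way, $U^{-1}\1_A\le\1_E$.

Choose sets $A_j\uparrow E$ of finite measure. Then $U\1_{A_j}\uparrow\1_{E'}$ for some $E'\subset E$. If $B\subset E$ has finite measure, then $U^{-1}\1_B=\1_A$ with $A\subset E$, and
\[
\1_B=\lim_jU\1_{A\cap A_j}\le\1_{E'}.
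\]
Thus $U_{s,0}\1_{A_j}\uparrow\1_E$ for every $s$.

Insert these solutions into \eqref{eq:weak}, with a test element $\phi\in D(\E)\cap L^1(M;\m)$. Dominated convergence gives
\[
\int_E\big(\Gamma(f,\phi)+\phi\,\Delta f\big)\,\d\m=0 .
\]
By density this holds for all $f\in D(\Delta)$ and $\phi\in D(\E)$. Consequently
\[
\int_M\1_E\,\phi\,\Delta f\,\d\m=\int_M\1_E\,f\,\Delta\phi\,\d\m\qquad\text{for all }f,\phi\in D(\Delta).
\]
As $\Delta$ is self-adjoint, $\1_E\phi\in D(\Delta)$ and $\Delta(\1_E\phi)=\1_E\Delta\phi$. So $\1_E$ commutes with the resolvent, and hence with $P_t$. In the irreducible case each $E_k$ is null or conull, so $\dim$ is constant.
\end{proof}

\section{Proof of Corollary~\ref{cor:RCD}}

Let $(M,\dist,\m)$ be an $\RCD(K,\infty)$ space and let $0<t\le1$. We use the following known facts.

There are probability measures $\nu_{t,x}=p_{t,x}\m$, converging weakly to $\delta_x$ as $t\to0$, such that $P_tf(x)=\int_Mf\,\d\nu_{t,x}$ is continuous in $x$ for bounded Borel $f$ \cite{AGS,AGMR}. For such $f$, Wang's Harnack inequality holds \cite{Li}:
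\begin{equation}\label{eq:harnack}
(P_tf(x))^2\le e^{C\dist(x,x')^2/t}\,P_t(f^2)(x'),\qquad x,x'\in M .
\end{equation}
For $u\in D(\E)$ and bounded $g\in L^2(M;\m)$, we have by \cite{Sa} and \cite{AGS,AGMR}
\begin{equation}\label{eq:grad}
|\nabla P_tu|\le e^{-Kt}P_t|\nabla u|,\qquad |\nabla P_tg|^2\le\Big(\frac1{2t}+C\Big)P_t(g^2).
\end{equation}
The first of these is the Hess--Schrader--Uhlenbrock inequality for exact forms.

By \eqref{eq:harnack}, $P_t\1_E$ vanishes either everywhere or nowhere. Hence the space is irreducible, and Theorem~\ref{thm:dim} gives the constant $n$. If $n=0$, then $M$ is a point by the Sobolev-to-Lipschitz property. We assume $n\ge1$.

Fix a countable dense subset $\mathscr T$ of $D(\E)$ consisting of functions $J_1P_tg$ with $g\in L^2(M;\m)$ bounded. These are test functions with bounded Laplacian, and we use their Lipschitz representatives. For $F=(f_1,\dots,f_k)\in\mathscr T^k$, let $G:=(\Gamma(f_i,f_j))_{i,j}$. Its entries are bounded elements of $D(\E)$. The gradients of $\mathscr T$ generate $L^2(TM)$, so for finite $k\le n$ the countably many sets $\{\det G>0\}$ cover $\m$-almost all of $M$.

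The first lemma is Malliavin's integration by parts argument \cite{Ma}.

\begin{lem}\label{lem:ac}
For every finite $k$ with $1\le k\le n$, we have $\m\ll\mathscr H^k$.
\end{lem}

\begin{proof}
Let $c_{ij}:=\det G\,({\rm cof}\,G)_{ij}$, a bounded element of $D(\E)$. For $\phi\in C_c^\infty(\R^k)$,
\[
\int_M(\partial_i\phi)(F)(\det G)^2\,\d\m=-\sum_j\int_M\phi(F)\big(c_{ij}\Delta f_j+\Gamma(c_{ij},f_j)\big)\,\d\m .
\]
So the distributional derivatives of the finite measure $F_*((\det G)^2\m)$ are finite measures. This measure is therefore absolutely continuous. If $\mathscr H^k(S)=0$, then $F(S)$ is Lebesgue null, and hence $\m(S\cap\{\det G>0\})=0$.
\end{proof}

Integrating \eqref{eq:harnack} in $x'$ shows that $\|p_{t,x}\|_2$ is bounded for $x$ in bounded sets. It follows that $P_tf$ is continuous for $f\in L^2(M;\m)$, and that $p_{t+s,x}=P_sp_{t,x}\in D(\Delta)$. We record the Cheeger inequality for heat kernel measures, with its standard semigroup proof.

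\begin{lem}\label{lem:cheeger}
For every bounded $u\in D(\E)$ and every $x\in M$,
\[
\int_M|u-P_tu(x)|\,\d\nu_{t,x}\le C\sqrt t\int_M|\nabla u|\,\d\nu_{t,x}.
\]
\end{lem}

\begin{proof}
For $g\in L^2(M;\m)$ with $|g|\le1$, \eqref{eq:grad} gives
\[
P_t(ug)-P_tu\,P_tg=2\int_0^tP_s\Gamma(P_{t-s}u,P_{t-s}g)\,\d s\le C\sqrt t\,P_t|\nabla u|\qquad\m\text{-a.e.}
\]
The first and last expressions are continuous, so the inequality between them holds at $x$. Let $g$ tend to the sign of $u-P_tu(x)$.
\end{proof}

From now on $n<\infty$. A measurable orthonormal frame identifies vector fields with $\R^n$-valued functions. The map $(t,x)\mapsto p_{t,x}\in D(\E)$ is Borel, so we may choose jointly measurable versions of $p_{t,x}(y)$ and of
\[
W_t(x,y):=\frac{\nabla p_{t,x}(y)}{p_{t,x}(y)} .
\]
By locality $\nabla p_{t,x}=0$ a.e.\ on $\{p_{t,x}=0\}$, and there we put $W_t:=0$. Both marginals of $\pi_t:=p_{t,x}(y)\,\m(\d x)\m(\d y)$ equal $\m$, and
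\begin{equation}\label{eq:incr}
\int(u(y)-u(x))^2\,\d\pi_t=2\int_Mu(u-P_tu)\,\d\m\le2t\,\E(u,u),\qquad u\in D(\E).
\end{equation}
The first part of the next lemma is a Fisher information bound; compare \cite{Ba} in the smooth setting.

\begin{lem}\label{lem:fisher}
For $\m$-a.e.\ $y$ and every $e\in\R^n$,
\begin{equation}\label{eq:fisher}
\int_M\la W_t(x,y),e\ra^2p_{t,x}(y)\,\m(\d x)\le\Big(\frac1{2t}+C\Big)|e|^2 .
\end{equation}
For every $f\in\Test$,
\begin{equation}\label{eq:score}
\int\Big(\la W_t(x,y),\nabla f(y)\ra+\frac{f(y)-f(x)}{2t}\Big)^2\d\pi_t\le C\E(f,f)+\|\Delta f\|_2^2 .
\end{equation}
\end{lem}

\begin{proof}
If $g$ is bounded with bounded support, then $P_tg=\int_Mg(x)p_{t,x}\,\m(\d x)$ as a Bochner integral in $D(\E)$. By \eqref{eq:grad}, for a.e.\ $y$,
\[
\Big|\int_Mg(x)W_t(x,y)p_{t,x}(y)\,\m(\d x)\Big|^2\le\Big(\frac1{2t}+C\Big)\int_Mg(x)^2p_{t,x}(y)\,\m(\d x).
\]
One null set serves for all rational simple functions over a countable ring of bounded sets generating the Borel $\sigma$-algebra. For a.e.\ $y$, both $p_{t,x}(y)$ and $|\nabla p_{t,x}|(y)$ are integrable in $x$ over bounded sets. So the inequality then holds for all bounded $g$ with bounded support. Taking for $g$ truncations of $\la W_t(\cdot,y),e\ra$ gives \eqref{eq:fisher}.

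Now expand the square in \eqref{eq:score}. By \eqref{eq:fisher} and \eqref{eq:incr}, the two squared terms contribute at most $(t^{-1}+C)\E(f,f)$. In the mixed term we integrate first in $y$:
\[
\int_M\la\nabla p_{t,x},\nabla f\ra\,(f-f(x))\,\d\m=f(x)\,P_t\Delta f(x)-P_t\big(f\Delta f+\Gamma(f)\big)(x).
\]
The last function has integral zero. By the spectral theorem, the mixed term is thus
\[
\frac1t\int_Mf\,P_t\Delta f\,\d\m\le-\frac1t\E(f,f)+\|\Delta f\|_2^2 .\qedhere
\]
\end{proof}

Fix $F\in\mathscr T^n$, $\lambda>0$ and a bounded Borel set $A$ on which $G\ge\lambda\,\mathrm{Id}$. Let $B$ be the $2$-neighbourhood of $A$; it has finite measure. Constants may now depend on $F$, $\lambda$ and $A$. For $x\in A$ put
\[
q_{t,x}(y):=\frac{\la G(x)^{-1}(F(y)-F(x)),F(y)-F(x)\ra}{4t},\qquad \varphi_{t,x}:=\log p_{t,x}+q_{t,x},
\]
and
\[
\omega_t(x):=\int_B|W_t(x,\cdot)+\nabla q_{t,x}|\,\d\nu_{t,x}.
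\]
The quantity $\omega_t(x)$ measures how far the heat kernel is from a Gaussian in the coordinates $F$. Each of its two terms separately has size about $t^{-1/2}$.

\begin{lem}\label{lem:gauss}
We have $\int_A\omega_t\,\d\m\le C$ for all $t\in\,]0,1]$.
\end{lem}

\begin{proof}
Write $\xi:=(F(y)-F(x))/2t$ and $Z:=W_t(x,y)+\nabla q_{t,x}(y)$. Then
\[
\la Z,\nabla f_i(y)\ra=\big(\la W_t,\nabla f_i(y)\ra+\xi_i\big)+\big((G(y)-G(x))G(x)^{-1}\xi\big)_i .
\]
If $G(y)\ge\frac\lambda2\mathrm{Id}$, these $n$ numbers control $|Z|$, because the dimension is $n$. Otherwise $|G(y)-G(x)|\ge\lambda/2$, and we use $|Z|\le|W_t|+C|\xi|$. In both cases
\[
|Z|\le C\sum_i\big|\la W_t,\nabla f_i(y)\ra+\xi_i\big|+C\,|G(y)-G(x)|\,(|W_t|+|\xi|).
\]
Integrate over $A\times B$ with respect to $\pi_t$. The first sum contributes at most $C$, by \eqref{eq:score} and $\m(A)<\infty$. In $L^2(A\times B;\pi_t)$, \eqref{eq:incr} bounds the norm of $G(y)-G(x)$ by $C\sqrt t$ and the norm of $\xi$ by $C/\sqrt t$. Summing \eqref{eq:fisher} over a basis of $\R^n$ bounds the norm of $W_t$ by $C/\sqrt t$. The Cauchy--Schwarz inequality finishes the proof.
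\end{proof}

The last bound on $W_t$ requires the dimension to be bounded on all of $B$, and not only on $A$. This is where Theorem~\ref{thm:dim} is needed.

\begin{proof}[\bf Proof of Corollary~\ref{cor:RCD}]
Lemma~\ref{lem:ac} gives (2) and the absolute continuity in (1). It remains to prove rectifiability. Put
\[
\eta_k(x):=2^{-k}\omega_{4^{-k}}(x)+2^k\int_0^{4^{-k}}\omega_s(x)\,\d s .
\]
By Lemma~\ref{lem:gauss}, $\sum_k\int_A\eta_k\,\d\m<\infty$, so $\eta_k\to0$ a.e.\ on $A$. By the theorems of Egorov and Lusin, almost all of $A$ is covered by countably many compact sets $A'\subset A$ on which $\eta_k\to0$ uniformly and $G$ is continuous. Fix such an $A'$. It suffices to find $c>0$ such that
\begin{equation}\label{eq:bilip}
|F(x)-F(x')|\ge c\,\dist(x,x')\qquad\text{for }x,x'\in A'\text{ with }\dist(x,x')\le c .
\end{equation}
In Steps 1 and 2, $x\in A'$ and $t=4^{-k}$ with $k$ large.

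\emph{Step 1: $\nu_{t,x}$ is concentrated at distance $O(\sqrt t)$ from $x$.} The functions $\Delta f_i$ and $\Delta(f_i^2)$ are bounded, so
\begin{equation}\label{eq:moment}
\int_M|F-F(x)|^2\,\d\nu_{s,x}\le Cs,\qquad 0<s\le1.
\end{equation}
It follows that $\int_B|\nabla p_{s,x}|\,\d\m\le\omega_s(x)+Cs^{-1/2}$. With $\psi:=(1-\dist(x,\cdot))_+$ we obtain
\begin{equation}\label{eq:conc}
\int_M\big(\dist(x,\cdot)\wedge1\big)\,\d\nu_{t,x}=\psi(x)-P_t\psi(x)=\int_0^t\E(\psi,p_{s,x})\,\d s\le C_1\sqrt t,
\end{equation}
where $C_1$ does not depend on $x$ or $k$.

\emph{Step 2: $\varphi_{t,x}$ is almost constant.} Let $c_{t,x}$ be a median of $\varphi_{t,x}$ under $\nu_{t,x}$, and let $\zeta:=1\wedge(2-\dist(x,\cdot))_+$. Consider
\[
u_\pm:=\zeta\cdot\big(1\wedge(\varphi_{t,x}-c_{t,x})_\pm\big).
\]
The second factor is a Lipschitz function of $p_{t,x}e^{q_{t,x}}\in D(\E)$. Hence $u_\pm\in D(\E)$, and $\int_M|\nabla u_\pm|\,\d\nu_{t,x}\le1+\omega_t(x)$. Each $u_\pm$ vanishes with probability at least $\frac12$, so Lemma~\ref{lem:cheeger} gives
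\[
\int_Mu_\pm\,\d\nu_{t,x}\le C\sqrt t\,(1+\omega_t(x))\le C\big(2^{-k}+\eta_k(x)\big).
\]
Together with \eqref{eq:conc}, this shows that $\varphi_{t,x}-c_{t,x}\to0$ in $\nu_{t,x}$-probability, uniformly in $x\in A'$.

\emph{Step 3: proof of \eqref{eq:bilip}.} If \eqref{eq:bilip} fails for every $c$, there are $x_j,x_j'\in A'$ with
\[
0<d_j:=\dist(x_j,x_j')\to0,\qquad |F(x_j)-F(x_j')|/d_j\to0 .
\]
Choose $t_j=4^{-k_j}$ with $d_j/(16C_1)<\sqrt{t_j}\le d_j/(8C_1)$, and write $\nu_j:=\nu_{t_j,x_j}$ and $\nu_j':=\nu_{t_j,x_j'}$. Let $B_j$ be the open ball of radius $d_j/2$ about $x_j$. By \eqref{eq:conc} and Markov's inequality,
\begin{equation}\label{eq:sep}
\nu_j(B_j)\ge\tfrac34,\qquad \nu_j'(B_j)\le\tfrac14 .
\end{equation}

Since $d_j^2/t_j$ is bounded, \eqref{eq:harnack} shows that convergence in $\nu_j$-probability and in $\nu_j'$-probability are equivalent. By \eqref{eq:moment}, the continuity of $G$ on $A'$, and $|F(x_j)-F(x_j')|=o(\sqrt{t_j})$, we have $q_{t_j,x_j}-q_{t_j,x_j'}\to0$ in probability.

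Step 2 now provides constants $c_j$ and sets $S_j$ such that $\nu_j(S_j)\to1$, $\nu_j'(S_j)\to1$, and $\log(\d\nu_j/\d\nu_j')=c_j+o(1)$ uniformly on $S_j$. Integrating over $S_j$ shows that $c_j\to0$. Hence $\nu_j-\nu_j'\to0$ in total variation, which contradicts \eqref{eq:sep}.
\end{proof}

\section{Examples}

\begin{example}[Sobolev flows on $\RCD$ spaces]\label{ex:rcd}
Let $M$ be an $\RCD(K,\infty)$ space, for instance a collapsed Ricci limit space. Let $W^{1,2}(TM)\supset H^{1,2}(TM)$ be the space of vector fields with a distributional covariant derivative in $L^2$; see \cite{Gi}. Suppose that $b\in L^2(I;W^{1,2}(TM))$, and that $b$ and $\dv b$ are bounded and supported in a fixed bounded set. Such drifts are the ones considered in \cite{CGP}.

We check that $b$ is admissible. Fix a time and $f\in\Test$. Put $u:=\nabla_bf$, and define $X\in L^2(TM)$ by $\la X,Z\ra=\la\nabla_Zb,\nabla f\ra+\la\nabla_b\nabla f,Z\ra$. The definition of $\nabla b$ says that
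\[
-\int_Mu\dv(h\nabla g)\,\d\m=\int_Mh\la X,\nabla g\ra\,\d\m,\qquad g,h\in\Test .
\]
Take $h=P_1\chi_j$, where the $\chi_j$ are $1/j$-Lipschitz cutoffs increasing to $1$. In the limit, $-\int_Mu\Delta g\,\d\m=\int_M\la X,\nabla g\ra\,\d\m$. The choice $g=P_{2t}u$ gives $\E(P_tu,P_tu)\le\|X\|_2^2$, so $u\in D(\E)$. The displayed identity then yields $\nabla u=X$. This is \eqref{eq:adm} with $\beta=|\nabla b|$.

Let $\mathsf F_s$ be the regular Lagrangian flow of $b$ from \cite{AT}. Regular scalar paths satisfy $h_s\circ\mathsf F_s-h_0=\int_0^s(Dh)_r\circ\mathsf F_r\,\d r$. Since $(\mathsf F_r)_*\m\le C\m$, this identity passes to strong solutions, and so $(U_{s,0}f)\circ\mathsf F_s=f$. Theorem~\ref{thm:PT} therefore gives
\[
\la\Pi_{s,0}X,\Pi_{s,0}Y\ra\circ\mathsf F_s=\la X,Y\ra\qquad\m\text{-a.e.}
\]
\end{example}

\begin{example}[A diffusion that cannot be tamed]
Irreducibility alone does not make the dimension constant. Let $M$ be the closed unit disc, and let $\m$ be the sum of the area measure and the length measure on $\partial M$. Let $\E$ be the closure on $C^\infty(M)$ of
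\[
\E(f,f)=\int_M|\nabla f|^2\,\d x+\int_{\partial M}|\partial_\theta f|^2\,\d\theta .
\]
This form is regular, strongly local and irreducible, and it admits a carr\'e du champ. Its dimension is $2$ in the interior and $1$ on the boundary, and both sets have positive measure. By Theorem~\ref{thm:dim}, Assumption~\ref{asmp} fails for every $\kappa$.
\end{example}

\end{document}
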